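\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.25in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ve}{\varepsilon}
\newcommand{\sumstar}{\sideset{}{^*}\sum}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
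\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\phi}{\varphi}

\title{Gaussian primes with a coordinate in a thin set}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We count primes $a^2+b^2$ with $b$ in any set of $x^{5/8+\ve}$ integers of size $x$ whose members rarely share a large factor, where the exponent $4/5$ was previously needed. It follows that $b$ can be made to omit a prescribed digit in any base $g\geq 3$, or any five decimal digits.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper shows that one coordinate of a Gaussian prime can be confined to a set with only $x^{5/8+\ve}$ elements up to $x$, with very little information about the structure of that set. Two consequences are recorded in the following result.

\begin{theorem}\label{thm:main}
There are infinitely many primes $a^2+b^2$ with $b\in\cB$, in each of the following cases.
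\begin{enumerate}
\item[(i)] $\cB$ is the set of positive integers all of whose digits in base $g$ lie in a given set $\cD\subset\{0,\dots,g-1\}$, with $\#\cD>g^{5/8}$.
\item[(ii)] $\cB$ is any set of primes such that $\sum_{b\in\cB}b^{-\sigma}$ diverges for some $\sigma>5/8$.
\end{enumerate}
\end{theorem}

The problem of restricting a coordinate to an unstructured set goes back to Fouvry and Iwaniec \cite{FoI}, who treated sets whose density is a negative power of $\log x$. Green and Sawhney \cite{GS} are now able to make both coordinates prime for suitable forms $a^2+nb^2$. Thinner sets were first handled one at a time, by exploiting their particular structure. Thus Friedlander and Iwaniec \cite{FrI} took $b$ to be a square, Heath-Brown and Li \cite{HBL} took it to be the square of a prime, and Merikoski \cite{M1} dealt with $b=u^2+1$ and $b=u^3+v^3$. Pratt \cite{P} showed that $b$ can omit three decimal digits. For general thin sets the best result that we know of is due to Merikoski \cite{M2}. He obtains an asymptotic formula for sets of at least $x^{4/5+\ve}$ integers of size $x$, provided that they do not contain too many multiples of one large integer. He also finds primes for every set of size $x^{1-\delta}$, with a small unspecified $\delta>0$. The recent work of Grimmelt, Merikoski, Pandey and Pascadi \cite{GMPP} counts primes $a^2+h$ for almost all $h$ in a short range, but its exceptional set is too large for it to apply to thin sets.

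Since $2^8>3^5$, part (i) covers one missing digit in every base $g\geq3$. In particular $b$ may be a sum of distinct powers of $3$. It also covers five missing decimal digits, so that all the digits of $b$ may be odd, for example. By \cite{FrI} and \cite{HB}, part (ii) applies to the primes $b=u^2+v^4$ and to the primes $b=u^3+2v^3$. All four of these examples have fewer than $x^{4/5}$ elements up to $x$.

Theorem \ref{thm:main} will be deduced from an asymptotic formula. Let $\chi_4$ be the non-principal character modulo $4$. The Hardy--Littlewood constant of the polynomial $a^2+b^2$ in the variable $a$ is
$$
\fS(b):=\prod_{p\nmid b}\left(1-\frac{\chi_4(p)}{p-1}\right).
$$

\begin{theorem}\label{thm:asymp}
Let $A,\ve>0$ and $C\geq 2$, and let $x\geq3$. Let $B\subset[x,Cx]$ be a set of integers such that $\#B\geq x^{5/8+\ve}$ and
\begin{equation}\label{eq:gcd}
\sum_{b,b'\in B}\gcd(b,b')^{\ve}\leq(\#B)^2(\log x)^C.
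\end{equation}
Then
$$
\sum_{b\in B}\Big|\sum_{1\leq a\leq x}\Lambda(a^2+b^2)-\fS(b)x\Big|
\ll_{A,C,\ve}\frac{x\,\#B}{(\log x)^A}.
$$
\end{theorem}

The implied constant is ineffective. The set $B$ may lie in a short interval, or in a single reduced residue class to a large modulus. The purpose of \eqref{eq:gcd} is to exclude sets such as the multiples of one large integer, which would bring in possible zeros of Hecke $L$-functions near $1$. We do not remove this hypothesis, nor do we reach the exponent $1/2$ that is known for the squares.

Our linear sums are treated by the method of Fouvry and Iwaniec \cite{FoI}. In the bilinear sums we follow \cite{FrI,HBL,M2} in using Cauchy's inequality to reach a congruence $b_2\equiv\omega b_1\bmod\Delta$, where $\Delta$ is a determinant, and in separating small moduli from large ones. The difficulty is that nothing is known about $B$ in residue classes. We expand the congruence in Ramanujan sums to moduli $q\mid\Delta$. For $q\leq x^{3/8}$ all the cancellation comes from the Gaussian variables, through a large sieve for points in the plane whose coordinates have a common denominator. For $q>x^{3/8}$ it all comes from $B$, whose size alone forces a saving in the fourth moment of its character sums. This rests on Huxley's large values theorem, which meets the large sieve at $q=x^{3/4}$ precisely when $\#B=x^{5/8}$.

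We deduce Theorem \ref{thm:main} in \S\ref{s:deduce}. In \S\ref{s:reduce} we reduce Theorem \ref{thm:asymp} to the study of linear and bilinear sums, which are estimated in \S\ref{s:linear} and \S\ref{s:bilinear}, respectively. The proof is completed in \S\ref{s:approx}.

\section{Theorem \ref{thm:asymp} implies Theorem \ref{thm:main}}\label{s:deduce}

We have $\phi(b)/b\ll\fS(b)\ll b/\phi(b)$. Moreover, for $x\leq b\leq Cx$,
\begin{equation}\label{eq:powers}
\#\{1\leq a\leq x: a^2+b^2\text{ is a perfect power}\}\ll_C x^{2/3},
\end{equation}
since there are at most $\tau(b^2)$ squares among these values. Hence, if $x$ is large, any set $B$ as in Theorem \ref{thm:asymp} contains an element $b$ for which $a^2+b^2$ takes a prime value.

If $B\subset[x,2x]$ is a set of at least $x^{5/8+\ve}$ primes, with $\ve$ small, then the left hand side of \eqref{eq:gcd} is at most $(\#B)^2+(2x)^\ve\#B\leq2(\#B)^2$ for large $x$. Applying Theorem \ref{thm:asymp} to the set of exceptions, with $A+1$ in place of $A$, we obtain the following result.

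\begin{corollary}\label{cor:primes}
Let $A,\ve>0$. For all but $O_{A,\ve}(x^{5/8+\ve})$ primes $b\in[x,2x]$ we have
$$
\Big|\sum_{1\leq a\leq x}\Lambda(a^2+b^2)-\fS(b)x\Big|\leq\frac{x}{(\log x)^A}.
$$
\end{corollary}

In case (ii) of Theorem \ref{thm:main}, choose $\ve$ with $5/8+2\ve<\sigma$. Then $\#(\cB\cap[x,2x])\geq x^{5/8+2\ve}$ for arbitrarily large $x$, and the corollary gives the result.

In case (i), write $\#\cD=g^\sigma$, so that $\sigma>5/8$. Take $x=g^k$ and $B=\cB\cap[x,gx)$. Then $\#B\asymp x^\sigma$. Suppose that $g^j\leq d<g^{j+1}$ with $j\leq k$. Once all but the last $j$ digits of $b$ are fixed, there is at most one way to complete $b$ to a multiple of $d$. Thus $B$ contains $O(d^{-\sigma}\#B)$ multiples of $d$, and the left hand side of \eqref{eq:gcd} is
$$
\ll(\#B)^2\sum_{d\geq1}d^{\ve-2\sigma}\ll(\#B)^2
$$
for small $\ve$. Theorem \ref{thm:asymp} therefore applies for all large $k$.

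\section{From primes to linear and bilinear sums}\label{s:reduce}

From now on $A,C,\ve$ are fixed, with $\ve\leq1/100$, and implied constants may depend on them. We assume that $x$ is large and put $X=x^2$ and $\cL=\log x$. A quantity is \emph{negligible} if it is $O_J(x\cL^{-J})$ for every $J$. We write $\e(t)=e^{2\pi it}$, and $\N$ denotes the norm on $\ZZ[i]$. Functions on non-zero ideals of $\ZZ[i]$ are also viewed as functions on non-zero elements, and $*$ is convolution over ideals. An element or ideal is \emph{primitive} if no rational integer exceeding $1$ divides it.

For a complex sequence $\lambda=(\lambda_b)$ supported on $[x,Cx]$, put $\ell_d:=\sum_{d\mid b}|\lambda_b|$. We call $\lambda$ \emph{admissible} if
\begin{equation}\label{eq:adm}
\ell_1\leq1,\qquad \|\lambda\|_2^2\leq x^{-5/8-\ve},\qquad \sum_{d\geq1}d^{\ve}\ell_d^2\leq\cL^C.
\end{equation}
We have $\sum_{d\mid n}d^{\ve/2}\ll n^\ve$. Hence, after halving $\ve$ and increasing $C$, any sequence supported on the set $B$ in Theorem \ref{thm:asymp} and bounded by $1/\#B$ is admissible. Throughout the rest of the paper $\lambda$ is an admissible sequence.

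Let $\delta=\cL^{-A-1}$. Fix a smooth function $F:\RR\to[0,1]$, supported on $[\delta,1]$ and equal to $1$ on $[2\delta,1-\delta]$, with $F^{(j)}\ll_j\delta^{-j}$. Since we may choose the signs of $\lambda_b$ freely, it suffices to prove that
\begin{equation}\label{eq:goal}
\sum_b\lambda_b\Big(\sum_aF(a/x)\Lambda(a^2+b^2)-\fS(b)\int F(a/x)\,da\Big)\ll x\cL^{-A}.
\end{equation}

Put $y=x^{1/\log\log x}$. An element or ideal is \emph{rough} if its norm has no prime factor less than $y$, and $\varrho$ is the indicator function of this property. A rough ideal of norm $O(X)$ has $O(\log\log x)$ prime factors, and so it has $\cL^{O(1)}$ divisors. Let $\rho_b(h)$ be the number of roots of $a^2+b^2\equiv0\bmod h$, and set
$$
V:=\prod_{p<y}\Big(1-\frac1p\Big)\Big(1-\frac{\chi_4(p)}p\Big),\qquad
V_b:=\prod_{p<y}\Big(1-\frac{\rho_b(p)}p\Big).
$$
Note that $V\gg\cL^{-1}$. Define
$$
F_b(t):=\frac{F(\sqrt{t-b^2}/x)}{2\pi\sqrt{t-b^2}}
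$$
for $t>b^2$, and $F_b(t):=0$ otherwise. This function is supported on $[X,(C^2+1)X]$ and has total variation $O(x^{-1}\cL^{O(1)})$. We compare the lines $\im\xi=b$ with the whole of $\ZZ[i]$ by means of
$$
E(f):=\sum_b\lambda_b\Big(\sum_aF(a/x)f(a+bi)-\frac{V_b}V\sum_{\xi\in\ZZ[i]}F_b(\N\xi)f(\xi)\Big).
$$
Let $\Lambda'$ and $\mu'$ be the von Mangoldt and M\"obius functions on ideals of $\ZZ[i]$.

\begin{lemma}\label{lem:reduce}
The left hand side of \eqref{eq:goal} differs from $E(\varrho\Lambda')$ by a negligible amount.
\end{lemma}

\begin{proof}
We have $\varrho\Lambda'(a+bi)=\Lambda(a^2+b^2)$ unless $a^2+b^2$ is a perfect power, a case which is covered by \eqref{eq:powers}. By the prime ideal theorem, the sum over $\xi$ differs negligibly from
$$
4\int F_b(t)\,dt=\frac4\pi\int F(a/x)\,da.
$$
Finally, $\rho_b(p)=1+\chi_4(p)$ if $p\nmid b$, and $\rho_b(p)=1$ otherwise. Since $L(1,\chi_4)=\pi/4$, the prime number theorem modulo $4$ gives $4V_b/(\pi V)=\fS(b)+O_J(\cL^{-J})$.
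\end{proof}

Let $Y=((C^2+1)X)^{1/5}$ and let $\mu'_Y$ be the restriction of $\mu'$ to ideals of norm at most $Y$. On ideals of norm at most $Y^5$, Heath-Brown's identity \cite{HBid} reads
$$
\Lambda'=\sum_{j=1}^5(-1)^{j-1}\binom5j(\mu'_Y)^{*j}*1^{*(j-1)}*\log\N.
$$
We multiply by the completely multiplicative function $\varrho$ and insert a smooth dyadic partition of unity in each variable. Thus $E(\varrho\Lambda')$ is a linear combination, with bounded coefficients, of $O(\cL^{10})$ terms
\begin{equation}\label{eq:pieces}
E(f_1*\dots*f_k),\qquad f_j(\fn)=\varrho(\fn)g_j(\fn)\psi(\N\fn/T_j).
\end{equation}
Here $k\leq10$ and $g_j\in\{\mu'_Y,1,\log\N\}$, while $\psi$ is a fixed smooth function supported on $[1/2,2]$. Moreover, $T_j\geq1$ and $T_1\cdots T_k\asymp X$. The convolution of any subset of the $f_j$ is bounded by $\cL^{O(1)}$.

We shall estimate these terms using two propositions. By a \emph{weight of size $T$} we mean a real smooth function $\kappa$, supported on $t\asymp T$, such that $t^j\kappa^{(j)}(t)\ll_j\cL^{c(j+1)}$ for some fixed $c$ and all $j\geq0$. We write $\varrho\kappa$ for the function $\fn\mapsto\varrho(\fn)\kappa(\N\fn)$.

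\begin{proposition}\label{prop:I}
Let $\kappa$ be a weight of size $T$, where $X^{2/9}\leq T\ll X$. Let $\alpha$ be supported on rough ideals, with $|\alpha|\leq1$. Then $E(\alpha*\varrho\kappa)$ is negligible.
\end{proposition}

For $z,w\in\CC$ put $[z,w]:=\im(\bar zw)$. A \emph{cell} is a subset of $\CC$ defined by restricting $|w|$ to an interval and $\arg w$ to an arc.

\begin{proposition}\label{prop:II}
For each $J>0$ there exists $J_1>0$ with the following property. Suppose that $x\leq ZW\ll x$ and $x^{7/9}\ll W^2\ll x^{11/9}$. Let $\alpha,\gamma:\ZZ[i]\to\CC$ be bounded by $1$, with $\alpha$ supported on $|z|\leq Z$ and $\gamma$ supported on primitive $w$ with $|w|\leq W$. Assume that
\begin{equation}\label{eq:balanced}
\Big|\sum_{\substack{w\in\cC\\ w\equiv u\bmod q}}\gamma(w)\Big|\leq W^2\cL^{-J_1}
\end{equation}
for all cells $\cC$, all integers $q\geq1$ and all $u\in\ZZ[i]$. Then
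\begin{equation}\label{eq:II}
\sum_{z,w}\alpha(z)\gamma(w)F\big(\re(\bar zw)/x\big)\lambda_{[z,w]}\ll_J x\cL^{-J}.
\end{equation}
\end{proposition}

\section{Evaluation of the linear sums}\label{s:linear}

\subsection{Technical tools}

The fundamental lemma of the sieve \cite[Thm.~19.1]{K} provides coefficients $\theta_h^\pm\in[-1,1]$, supported on square-free $h\leq x^{1/100}$ composed of primes less than $y$, such that
\begin{equation}\label{eq:sieve1}
\sum_{h\mid\N\xi}\theta_h^-\leq\varrho(\xi)\leq\sum_{h\mid\N\xi}\theta_h^+.
\end{equation}
Furthermore, for any multiplicative function $g$ with $0\leq g(p)\leq\min\{2/p,1/2\}$, they satisfy
\begin{equation}\label{eq:sieve2}
\sum_h\theta_h^\pm g(h)=\prod_{p<y}(1-g(p))+O_J(\cL^{-J}).
\end{equation}
Indeed, the relative error is $O(s^{-s/2})$ with $s=(\log\log x)/100$. On counting points of a disc in residue classes modulo $h$, we deduce that
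\begin{equation}\label{eq:rough}
\sum_{\N w\leq t}\varrho(w)=\pi Vt+O_J(t\cL^{-J})\qquad(t\geq x^{1/3}).
\end{equation}

We also need the large sieve of Fouvry and Iwaniec \cite[Lemma~2]{FoI}, which states that
\begin{equation}\label{eq:roots}
\sum_{M\leq m<2M}\ \sum_{\substack{\nu\bmod m\\ \nu^2\equiv-1\bmod m}}\Big|\sum_{1\leq l\leq L}c_l\e(\nu l/m)\Big|^2\ll(M+L)\sum_l|c_l|^2.
\end{equation}
For an ideal $\fm$, let $\varpi_b(\fm)$ be the density of the integers $a$ for which $\fm\mid a+bi$. The next result is a smooth form of their level of distribution estimate.

\begin{lemma}\label{lem:level}
Put $\eta=1/1000$. Let $\Psi(a,b)$ be supported on $0\leq a\leq x$, with $\partial_a^j\Psi\ll_jx^{-j(1-\eta)}$ for all $j\geq0$. Then
$$
\sum_{\N\fm\leq x^{8/5}}\Big|\sum_b\lambda_b\Big(\sum_{a:\ \fm\mid a+bi}\Psi(a,b)-\varpi_b(\fm)\int\Psi(a,b)\,da\Big)\Big|\ll x^{1-1/200}.
$$
\end{lemma}

\begin{proof}
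Write $\fm=n\fm_0$, with $\fm_0$ primitive of norm $m$. Such ideals $\fm_0$ correspond to the roots of $\nu^2\equiv-1\bmod m$, in such a way that $\fm\mid a+bi$ if and only if $b=nc$ for some $c\in\ZZ$ and $a\equiv\nu b\bmod nm$. We apply Poisson summation and substitute $a=u/k$ in the Fourier transform. The sum over $b$ becomes
$$
\frac1{nm}\sum_{k\neq0}\sum_c\frac{\lambda_{nc}}{|k|}\e\Big(\frac{\nu kc}m\Big)\int\Psi(u/k,nc)\e\Big(-\frac u{nm}\Big)du.
$$
Fix $n$ and a range $M\leq m<2M$, where $M\leq x^{8/5}/n^2$. Repeated integration by parts allows us to discard $|k|>nMx^{2\eta-1}$. We split the remaining $k$ by sign and into ranges $K\leq|k|<2K$, in which $|u|\leq2Kx$.

For fixed $u$, group the terms according to $l=|k|c\ll Mx^{2\eta}$. The resulting coefficients are independent of $m$ and $\nu$, and the sum of their squared moduli is at most $x^{o(1)}K^{-1}\|\lambda\|_2^2$. There are $O(M)$ pairs $(m,\nu)$. By Cauchy's inequality and \eqref{eq:roots}, this range contributes
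$$
\ll x^{o(1)}\frac{Kx}{nM}M^{1/2}\big(Mx^{2\eta}K^{-1}\big)^{1/2}\|\lambda\|_2
\ll n^{-3/2}x^{1/2+4/5-5/16+2\eta+o(1)}.
$$
Since $1/2+4/5-5/16=79/80$, the lemma follows on summing over $n,M$ and $K$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:I}}

Any weight is a difference of two non-negative weights, so we may suppose that $\kappa\geq0$. Only ideals $\fd$ with $\N\fd\ll X^{7/9}$ in the support of $\alpha$ contribute. For such $\fd$, put
$$
\Psi_\fd(a,b):=F(a/x)\kappa\Big(\frac{a^2+b^2}{\N\fd}\Big),\qquad
I(\fd,b):=\frac{V_b}{\N\fd}\int\Psi_\fd(a,b)\,da.
$$
By \eqref{eq:rough} and partial summation,
$$
\frac{V_b}V\sum_wF_b(\N\fd\,\N w)\varrho(w)\kappa(\N w)=I(\fd,b)+O_J\Big(\frac{x\cL^{-J}}{\N\fd}\Big).
$$
It therefore suffices to show that $\sum_{\fd,b}\alpha(\fd)\lambda_b(H(\fd,b)-I(\fd,b))$ is negligible, where
$$
H(\fd,b):=\sum_{a:\ \fd\mid a+bi}\varrho(a+bi)\Psi_\fd(a,b).
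$$
Let $H^\pm$ be the sums obtained on replacing $\varrho$ by its bounds in \eqref{eq:sieve1}. We have $|H-H^+|\leq H^+-H^-$, and the hypotheses hold equally for $|\alpha|$ and $|\lambda|$. Thus it is enough to prove the claim with $H^\pm$ in place of $H$.

The condition $p\mid\N\xi$ has indicator function $\one_{\fp\mid\xi}+\one_{\bar\fp\mid\xi}-\one_{p\mid\xi}$ when $p=\fp\bar\fp$ splits, and $\one_{\fp\mid\xi}$ when $\fp$ is the only prime above $p$. Hence $H^\pm$ is a combination, with coefficients bounded by $1$, of sums of $\Psi_\fd$ over $\fd\fh\mid a+bi$. Here $\N\fh\leq x^{1/50}$ is composed of primes less than $y$. The ideal $\fm=\fd\fh$ determines both of its factors, and $\N\fm\leq x^{8/5}$.

To remove the dependence of $\Psi_\fd$ on $\fd$, write $\kappa(t)=\int\tilde\kappa(v)t^{iv}dv$. Then $\tilde\kappa(v)\ll_j\cL^{O_j(1)}(1+|v|)^{-j}$, so that the range $|v|>x^\eta$ can be discarded. For the other $v$ we apply Lemma \ref{lem:level} to $F(a/x)(a^2+b^2)^{iv}$. By the Chinese remainder theorem, this allows us to replace $H^\pm(\fd,b)$, with negligible total error, by
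$$
\varpi_b(\fd)\sum_h\theta_h^\pm\frac{\rho_b(h)}h\int\Psi_\fd(a,b)\,da.
$$
The sum over $h$ is $V_b+O_J(\cL^{-J})$, by \eqref{eq:sieve2}. If $\fd$ is primitive then $\varpi_b(\fd)=1/\N\fd$. The sum of $\varpi_b(\fd)+1/\N\fd$ over the imprimitive rough $\fd$ is $O(\cL^{O(1)}/y)$, because $b$ has $\cL^{O(1)}$ divisors free of primes less than $y$. The proposition follows.

\section{Handling the bilinear sums}\label{s:bilinear}

\subsection{Technical tools}

We begin with the fourth moment that is responsible for the exponent $5/8$. Let $(c_n)$ be supported on $1\leq n\leq Cx$, and put $D(\chi)=\sum_nc_n\chi(n)$ and $G=\|c\|_2^2$. A star on a sum over characters restricts it to primitive ones. The large sieve \cite[Thm.~7.13]{IK} gives
\begin{equation}\label{eq:LS}
\sum_{q\leq Q}\ \sumstar_{\chi\bmod q}|D(\chi)|^2\ll(Q^2+x)G.
\end{equation}
By Huxley's large values theorem \cite[Thm.~9.18]{IK}, the number of primitive characters of conductor at most $Q$ with $|D(\chi)|\geq\sigma$ is
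\begin{equation}\label{eq:Huxley}
\ll\big(Gx\sigma^{-2}+G^3xQ^2\sigma^{-6}\big)(\log Qx)^{O(1)}.
\end{equation}

\begin{lemma}\label{lem:fourth}
For $1\leq Q\leq x^{5/4}$, let
$$
M(Q):=\frac1Q\sum_{Q\leq q<2Q}\ \sumstar_{\chi\bmod q}|D(\chi)|^4.
$$
\begin{enumerate}
\item[(i)] We have $M(Q)\ll x^{o(1)}(\|c\|_1^4+QG^2)$.
\item[(ii)] If $\|c\|_1\leq1$, $G\leq x^{-5/8-\ve}$ and $Q\geq x^{3/8-\ve/2}$, then $M(Q)\ll x^{-\ve/3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
On extending the sum to all characters and using orthogonality, we obtain
$$
M(Q)\leq2\sum_{q<2Q}\ \sum_{n_1n_2\equiv n_3n_4\bmod q}|c_{n_1}c_{n_2}c_{n_3}c_{n_4}|.
$$
By the divisor bound, the terms with $n_1n_2\neq n_3n_4$ contribute at most $x^{o(1)}\|c\|_1^4$, and the others contribute at most $x^{o(1)}QG^2$. This proves (i).

We turn to (ii). If $Q\geq x^{3/4}$, then the large sieve applied to $D(\chi)^2$, which has length $O(x^2)$, gives
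$$
M(Q)\ll x^{o(1)}(Q+x^2/Q)G^2\ll x^{-2\ve+o(1)}.
$$
Suppose that $Q<x^{3/4}$. By \eqref{eq:LS}, the characters with $|D(\chi)|<x^{-1/16}$ contribute
$$
\ll x^{-1/8}(Q+x/Q)G\ll x^{-\ve}.
$$
For $x^{-1/16}\leq\sigma\leq1$, it follows from \eqref{eq:Huxley} that the characters with $\sigma\leq|D(\chi)|<2\sigma$ contribute
$$
\ll x^{o(1)}\big(Gx/Q+G^3x^{9/8}Q\big)\ll x^{o(1)}\big(x^{-\ve/2}+x^{-3\ve}\big).
$$
Since $|D(\chi)|\leq1$, it remains to sum over $O(\cL)$ dyadic values of $\sigma$.
\end{proof}

Next we record a large sieve for rational points of the plane. We identify $\ZZ[i]$ with $\ZZ^2$ and put $\widehat\gamma(\mathbf t)=\sum_w\gamma(w)\e(\mathbf t\cdot w)$, for $\mathbf t\in(\RR/\ZZ)^2$.

\begin{lemma}\label{lem:plane}
Let $|\gamma|\leq1$, with $\gamma$ supported on $|w|\leq W$, and let $1\leq R\leq W$. Then the sum of $|\widehat\gamma(\mathbf t)|^2$ over the points $\mathbf t$ of order at most $R$ is $O(W^4(1+R^2/W))$.
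\end{lemma}

\begin{proof}
By the two-dimensional large sieve \cite{Hux}, the sum over any $W^{-1}$-separated set is $O(W^2\|\gamma\|_2^2)=O(W^4)$. It therefore suffices to show that $O(1+R^2/W)$ of our points lie within $1/W$ of a given point $(t_1,t_2)$. They give distinct primitive integer vectors $(r,a_1,a_2)$ in the symmetric convex body
$$
|r|\leq R,\qquad|a_1-rt_1|\leq R/W,\qquad|a_2-rt_2|\leq R/W,
$$
which lies in a cylinder of length $O(R)$ and radius $O(R/W)$. If the integer points of this body span at most a line, then at most two of them are primitive. If they span a plane, then their number is at most a constant times the area of the section, which is $O(R^2/W)$. Otherwise their number is at most a constant times the volume, which is $O(R^3/W^2)=O(R^2/W)$.
\end{proof}

Let $w_1,w_2$ be primitive, with $|w_1|,|w_2|\leq W$ and $\Delta:=[w_1,w_2]\neq0$. On extending $w_1$ to a basis of $\ZZ^2$, one sees that there is a unique $\omega\in(\ZZ/\Delta\ZZ)^*$ with $w_2\equiv\omega w_1\bmod\Delta$. We call $(\Delta,\omega)$ the \emph{type} of the pair. The map $z\mapsto\mathbf b=([z,w_1],[z,w_2])$ is a bijection from $\ZZ[i]$ to the lattice
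\begin{equation}\label{eq:lattice}
\{(b_1,b_2)\in\ZZ^2:b_2\equiv\omega b_1\bmod\Delta\},
\end{equation}
since its image lies in this lattice and has index $|\Delta|$ in $\ZZ^2$. Its inverse is given by
\begin{equation}\label{eq:z}
z=\frac{b_2w_1-b_1w_2}\Delta.
\end{equation}

\begin{lemma}\label{lem:types}
Suppose that $ZW\ll x$.
\begin{enumerate}
\item[(i)] There are $O(W^2/|\Delta|)$ pairs of a given type $(\Delta,\omega)$.
\item[(ii)] Given also $b_1,b_2\geq x$, only $O(1)$ of these pairs have $|z|\leq2Z$ in \eqref{eq:z}.
\item[(iii)] For any $D\geq1$ we have
$$
\sum_{0<|\Delta|\leq D}\ \sum_{\omega\in(\ZZ/\Delta\ZZ)^*}\ \sum_{b_2\equiv\omega b_1\bmod\Delta}|\lambda_{b_1}\lambda_{b_2}|\ll D\cL^C.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
The vectors $\mathbf r=(\re w_1,\re w_2)$ and $\mathbf s=(\im w_1,\im w_2)$ have length at most $2W$ and form a basis of \eqref{eq:lattice}. A rectangle of area $O(|\Delta|)$ centred at the origin contains $O(1)$ bases of this lattice. Indeed, if it contains one basis, then Cramer's rule shows that all its lattice points have bounded coordinates in that basis.

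Suppose that the longer of $\mathbf r,\mathbf s$ has length in $[L,2L)$, so that $|\Delta|\ll L^2\ll W^2$. On rounding its direction to a multiple of $|\Delta|/L^2$, we see that both vectors lie in one of $O(L^2/|\Delta|)$ fixed rectangles with sides $O(L)$ and $O(|\Delta|/L)$. Summing over dyadic $L$ gives (i).

In (ii), we have $|\det(\mathbf b,\mathbf r)|,|\det(\mathbf b,\mathbf s)|\leq2Z|\Delta|$. Thus $\mathbf r$ and $\mathbf s$ lie within $2Z|\Delta|/x$ of the line $\RR\mathbf b$, and so they lie in a single rectangle of area $O(|\Delta|)$.

Finally, given $b_1,b_2$ and $\Delta$, there are at most $\gcd(b_1,b_2,\Delta)$ choices for $\omega$. Hence the sum in (iii) is at most
$$
2D\sum_{b_1,b_2}|\lambda_{b_1}\lambda_{b_2}|\,\tau(\gcd(b_1,b_2))=2D\sum_d\ell_d^2,
$$
and we may apply \eqref{eq:adm}.
\end{proof}

\subsection{Preliminary analysis of the bilinear sum}

We now start the proof of Proposition \ref{prop:II}. Implied constants may depend on $J$ for the rest of this section. Fix a smooth function $\Phi:\CC\to[0,1]$ which equals $1$ on $|u|\leq1$ and vanishes for $|u|\geq2$. By Cauchy's inequality, \eqref{eq:II} will follow from the bound
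\begin{equation}\label{eq:S}
S:=\sum_{z\in\ZZ[i]}\Phi(z/Z)\Big|\sum_w\gamma(w)F\big(\re(\bar zw)/x\big)\lambda_{[z,w]}\Big|^2\ll W^2\cL^{-2J}.
\end{equation}

Expand the square. If $[w_1,w_2]=0$ then $w_1=w_2$, since both are primitive and $\lambda$ is supported on positive integers. By the divisor bound, the equation $[z,w]=b$ has $O(x^{1+o(1)})$ solutions in our ranges. These terms therefore contribute $O(x^{1+o(1)}\|\lambda\|_2^2)=O(x^{3/8})$, which is acceptable. In the other terms we replace $z$ by $(b_1,b_2)$. Put $\delta_1=\cL^{-2J-C}$. By parts (ii) and (iii) of Lemma \ref{lem:types}, the terms with $0<|\Delta|\leq2\delta_1W^2$ have total modulus $O(W^2\cL^{-2J})$. Hence
$$
S=W^{-2}\sum_{\substack{w_1,w_2\\ \Delta\neq0}}\gamma(w_1)\overline{\gamma(w_2)}\,|\Delta|
\sum_{b_2\equiv\omega b_1\bmod\Delta}\lambda_{b_1}\overline{\lambda_{b_2}}\,\Omega+O(W^2\cL^{-2J}),
$$
where, with $z$ given by \eqref{eq:z},
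$$
\Omega:=\frac{W^2}{|\Delta|}\Big(1-\Phi\Big(\frac\Delta{\delta_1W^2}\Big)\Big)\Phi\Big(\frac zZ\Big)F\Big(\frac{\re(\bar zw_1)}x\Big)F\Big(\frac{\re(\bar zw_2)}x\Big).
$$
As a function of the continuous variables $w_1/W,w_2/W,b_1/x,b_2/x$, this has supremum and Lipschitz constant $O(\cL^c)$, for some $c$ depending on $J$.

Put $\delta_2=\cL^{-c-C-2J}$. We partition the disc $|w|\leq W$ into $O(\delta_2^{-2})$ cells of diameter $O(\delta_2W)$, and $[x,Cx]$ into $O(\delta_2^{-1})$ intervals of length at most $\delta_2x$. On each product of two cells and two intervals we replace $\Omega$ by a constant. By parts (i) and (iii) of Lemma \ref{lem:types}, this changes $S$ by $O(\delta_2\cL^{c+C}W^2)$, which is acceptable. We are left with $O(\delta_2^{-6})$ sums
$$
S':=\sum_{\substack{w_1,w_2\\ \Delta\neq0}}\gamma_1(w_1)\gamma_2(w_2)\,|\Delta|\sum_{b_2\equiv\omega b_1\bmod\Delta}\lambda^{(1)}_{b_1}\lambda^{(2)}_{b_2},
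$$
in which $\gamma_1,\gamma_2$ are restrictions of $\gamma,\bar\gamma$ to cells, and $|\lambda_b^{(j)}|\leq|\lambda_b|$. To establish \eqref{eq:S} for sufficiently large $J_1$, it now suffices to prove that
\begin{equation}\label{eq:S'}
S'\ll_{J_1}W^4\cL^{C+2-\ve J_1/20}.
\end{equation}

Let $c_q$ denote the Ramanujan sum. Since $|\Delta|\one_{\Delta\mid n}=\sum_{q\mid\Delta}c_q(n)$, we have
$$
S'=\sum_{q\leq W^2}S_q,\qquad S_q:=\sum_{\omega\in(\ZZ/q\ZZ)^*}K_q(\omega)P_q(\omega),
$$
where
$$
K_q(\omega):=\sum_{b_1,b_2}\lambda^{(1)}_{b_1}\lambda^{(2)}_{b_2}c_q(b_2-\omega b_1),\qquad
P_q(\omega):=\sum_{\substack{w_2\equiv\omega w_1\bmod q\\ \Delta\neq0}}\gamma_1(w_1)\gamma_2(w_2).
$$

We need the multiplicative Fourier coefficients $\widehat K_q(\chi):=\sum_\omega K_q(\omega)\chi(\omega)$. Opening the Ramanujan sum gives $\widehat K_q(\chi)=\chi(-1)G_1(\chi)G_2(\bar\chi)$, where
$$
G_j(\chi):=\sum_b\lambda_b^{(j)}\sum_{a\bmod q}\chi(a)\e(ab/q).
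$$
Suppose that $\chi$ is induced by the primitive character $\chi_1$ modulo $q_1$, and write $q=q_1k$. Removing the condition $\gcd(a,k)=1$ by M\"obius inversion, we find that
$$
\sum_{a\bmod q}\chi(a)\e(ab/q)=\mathfrak g(\chi_1)\sum_{d\mid\gcd(b,k)}d\,\mu(k/d)\chi_1(k/d)\bar\chi_1(b/d),
$$
where the Gauss sum $\mathfrak g(\chi_1)$ has modulus $q_1^{1/2}$. Put
$$
L_d(\chi_1):=\max\Big\{\Big|\sum_n\lambda^{(1)}_{dn}\bar\chi_1(n)\Big|,\ \Big|\sum_n\lambda^{(2)}_{dn}\chi_1(n)\Big|\Big\}\leq\ell_d.
$$
Then Cauchy's inequality yields
\begin{equation}\label{eq:Khat}
|\widehat K_q(\chi)|\leq q_1\tau(k)\sum_{d\mid k}d^2L_d(\chi_1)^2\leq q\tau(q)\sum_{d\mid q}d\,\ell_d^2.
\end{equation}

\subsection{Removal of the large moduli}

Put $Q_0=x^{3/8}$.

\begin{lemma}\label{lem:large}
We have $\sum_{Q_0<q\leq W^2}|S_q|\ll W^4x^{-\ve^2/20}$.
\end{lemma}

\begin{proof}
A class modulo $q$ has $j$ lifts modulo $qj$. Hence Lemma \ref{lem:types}(i) gives
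$$
P_q(\omega)\ll\sum_{j\leq W^2/q}j\cdot\frac{W^2}{qj}\leq\frac{W^4}{q^2}.
$$
We split the expansion $K_q=\phi(q)^{-1}\sum_\chi\widehat K_q(\chi)\bar\chi$ according to the conductor $q_1$, and apply Cauchy's inequality and Parseval's identity to each part. With \eqref{eq:Khat} and Minkowski's inequality, this leads to
$$
\sum_\omega|K_q(\omega)|\leq\sum_{q_1k=q}q_1\tau(k)\sum_{d\mid k}d^2\Big(\ \sumstar_{\chi_1\bmod q_1}L_d(\chi_1)^4\Big)^{1/2}.
$$
Write $k=dm$, divide the range of $q_1$ dyadically and use Cauchy's inequality again. We obtain
$$
\sum_{Q_0<q\leq W^2}|S_q|\ll W^4x^{o(1)}\sum_{d,m\geq1}\frac1{m^2}\max_Q
\Big(\frac1Q\sum_{Q\leq q_1<2Q}\ \sumstar_{\chi_1\bmod q_1}L_d(\chi_1)^4\Big)^{1/2},
$$
where the maximum is over $\max\{1,Q_0/(2dm)\}\leq Q\leq W^2$.

When $dm\leq x^{\ve/10}$ we apply Lemma \ref{lem:fourth}(ii) to the sequences $(\lambda^{(j)}_{dn})_n$. These terms contribute $O(x^{\ve/10-\ve/6})$ to the sum over $d$ and $m$. By Lemma \ref{lem:fourth}(i) and \eqref{eq:adm}, the remaining terms contribute
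$$
\ll x^{o(1)}\sum_{dm>x^{\ve/10}}\frac1{m^2}\Big(\ell_d^2+W\sum_{d\mid b}|\lambda_b|^2\Big)
\ll x^{o(1)}\big(x^{-\ve^2/10}+W\|\lambda\|_2^2\big).
$$
Since $W\|\lambda\|_2^2\ll x^{11/18-5/8}=x^{-1/72}$, the lemma follows.
\end{proof}

\subsection{The small moduli}

For $q\leq Q_0$, let $P_q^+$ and $S_q^+$ be defined like $P_q$ and $S_q$, but without the condition $\Delta\neq0$. This adds the $O(W^2)$ pairs with $w_2=\pm w_1$. As $|K_q(\omega)|\leq q$, we have
\begin{equation}\label{eq:restore}
\sum_{q\leq Q_0}|S_q^+-S_q|\ll Q_0^2W^2\ll W^4x^{-1/36}.
\end{equation}
For $u\in\ZZ[i]/q\ZZ[i]$, put $\Gamma_j(u)=\sum_{w\equiv u\bmod q}\gamma_j(w)$. Then $P_q^+(\omega)=\sum_u\Gamma_1(u)\Gamma_2(\omega u)$, so that
$$
\sum_\omega P_q^+(\omega)\bar\chi(\omega)=\frac1{\phi(q)}\sum_u\Big(\sum_{n\bmod q}\chi(n)\Gamma_1(nu)\Big)\Big(\sum_{n\bmod q}\bar\chi(n)\Gamma_2(nu)\Big).
$$
By orthogonality, the sum over $\chi$ of the modulus of this expression is at most $\phi(q)\sum_u(|\Gamma_1(u)|^2+|\Gamma_2(u)|^2)$.

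Let $U(r)$ be the sum of $|\widehat\gamma_1(\mathbf t)|^2+|\widehat\gamma_2(\mathbf t)|^2$ over the points $\mathbf t$ of exact order $r$. Parseval's identity gives
\begin{equation}\label{eq:parseval}
\sum_{r\mid q}U(r)=q^2\sum_u\big(|\Gamma_1(u)|^2+|\Gamma_2(u)|^2\big).
\end{equation}
On expanding $K_q$ in characters and using \eqref{eq:Khat}, we conclude that
\begin{equation}\label{eq:small}
\sum_{q\leq Q_0}|S_q^+|\leq\sum_{q\leq Q_0}\frac{\tau(q)}q\sum_{d\mid q}d\,\ell_d^2\sum_{r\mid q}U(r).
\end{equation}

Note that $Q_0/W\ll x^{3/8-7/18}=x^{-1/72}$. In particular $\Gamma_j(u)\ll W^2/q^2$, so that \eqref{eq:parseval} is $O(W^4)$. By \eqref{eq:adm}, the terms of \eqref{eq:small} with $d>x^{1/100}$ therefore contribute $O(W^4x^{-\ve/200})$. On summing over $q$, we find that the other terms contribute
$$
\ll\cL^2\sum_{d\leq x^{1/100}}\ell_d^2\sum_{r\leq Q_0}\tau(d)\tau(r)\frac{\gcd(d,r)}rU(r).
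$$
By Lemma \ref{lem:plane} and dyadic summation, the part with $r>W^{1/2}$ is
$$
\ll x^{1/100+o(1)}W^4Q_0/W\ll W^4x^{-1/300}.
$$
For $r\leq W^{1/2}$ we use $\gcd(d,r)/r\leq(d/r)^{\ve/2}$. Then \eqref{eq:adm} shows that this part is
$$
\ll\cL^{C+2}\sum_{r\leq W^{1/2}}r^{-\ve/4}U(r).
$$
The hypothesis \eqref{eq:balanced} and \eqref{eq:parseval} give $U(r)\ll r^4W^4\cL^{-2J_1}$. We use this for $r\leq\cL^{J_1/5}$ and Lemma \ref{lem:plane} for the remaining $r$. Thus the last sum is $O(W^4\cL^{-\ve J_1/20})$.

Together with \eqref{eq:restore} and Lemma \ref{lem:large}, these estimates prove \eqref{eq:S'}, and with it Proposition \ref{prop:II}.

\section{Approximating the coefficients}\label{s:approx}

\subsection{Construction of the approximation}

The convolutions in \eqref{eq:pieces} need not satisfy \eqref{eq:balanced}. As in \cite{HB} and \cite{BHB}, we remedy this by subtracting a simpler function with the same local distribution.

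Consider the functions $\Xi(w)=\chi(w)(w/|w|)^m$, where $\chi$ is a character of $(\ZZ[i]/q\ZZ[i])^*$ and $m\in\ZZ$. We call $\Xi$ \emph{principal} if $\chi$ is principal and $m=0$. If $\Xi$ is non-principal and $\Xi(i)=1$, then the Siegel--Walfisz theorem for Hecke characters \cite{Mit} states that
\begin{equation}\label{eq:SW}
\sum_{\N\fp\leq t}\Xi(\fp)\ll_Jt(\log t)^{-J},
\end{equation}
for any fixed $J$, provided that $q,|m|\leq(\log t)^J$.

\begin{lemma}\label{lem:SW}
Let $J>0$ and $g\in\{1,\mu'\}$. Suppose that $\Xi$ is non-principal, with $\Xi(i)=1$ and $q,|m|\leq\cL^J$. Then, for $1\leq t\ll X$,
$$
\sum_{1<\N\fn\leq t}\varrho(\fn)g(\fn)\Xi(\fn)\ll_Jt\cL^{-J}.
$$
\end{lemma}

\begin{proof}
There are $O(t/y)$ rough ideals in the sum that are divisible by a product of two prime ideals of equal norm. We may therefore restrict to $\fn=\fm\fp$, where $\N\fp$ exceeds the norm of every prime factor of $\fm$. For fixed $\fm$, the ideal $\fp$ runs over the rough primes with norm in a subinterval of $[y,t/\N\fm]$, and $g(\fm\fp)$ is constant. Primes of degree two contribute $O((t/\N\fm)^{1/2})$. Since $\log y\geq\cL^{1/2}$, it follows from \eqref{eq:SW} that the sum over $\fp$ is $O_J(t\cL^{-J-1}/\N\fm)$. We now sum over $\fm$.
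\end{proof}

\begin{lemma}\label{lem:approx}
Let $\beta$ be the convolution of some of the functions $f_j$ in \eqref{eq:pieces}. Let $T$ be the product of the corresponding $T_j$, and assume that $T\geq X^{7/18}$. For any fixed $J_2\geq1$ there is a weight $\kappa$ of size $T$ such that $\gamma:=\beta-\varrho\kappa$ satisfies
$$
\gamma(w)\ll\cL^{c_0}\qquad\text{and}\qquad
\sum_{\substack{w\in\cC\\ w\equiv u\bmod q}}\gamma(w)\ll_{J_2}T\cL^{c_0-J_2},
$$
for all cells $\cC$ and all $q$ and $u$. The exponent $c_0$ is independent of $J_2$.
\end{lemma}

\begin{proof}
In this proof the exponents written $O(1)$ are independent of $J_2$. Fix a smooth function $\psi_0\geq0$, supported on $[-1,1]$ and with integral $1$. Put $T'=T\cL^{-J_2}$ and
$$
\kappa(t):=\frac1{\pi VT'}\sum_{w\in\ZZ[i]}\beta(w)\psi_0\Big(\frac{t-\N w}{T'}\Big).
$$
The sum has $O(T')$ non-zero terms. Hence $\kappa$ is a weight of size $T$, and both $\kappa$ and $\gamma$ are $O(\cL^{O(1)})$. By \eqref{eq:rough} and partial summation,
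$$
\sum_{\N w\leq t}\varrho(w)\kappa(\N w)=\pi V\int_0^t\kappa(s)\,ds+O(T')=\sum_{\N w\leq t}\beta(w)+O(T'\cL^{O(1)}).
$$
Thus
\begin{equation}\label{eq:principal}
\sum_{\N w\leq t}\gamma(w)\ll T\cL^{O(1)-J_2}.
\end{equation}
Next, for any fixed $J$ and any non-principal $\Xi$ with $q,|m|\leq\cL^J$, we claim that
\begin{equation}\label{eq:nonprincipal}
\sum_{\N w\leq t}\gamma(w)\Xi(w)\ll_{J,J_2}T\cL^{-J}.
\end{equation}
The sum vanishes unless $\Xi(i)=1$. The part coming from $\varrho\kappa$ is then handled by Lemma \ref{lem:SW} and partial summation. One of the factors of $\beta$ has $T_j\geq x^{1/15}$. We treat that factor in the same way and sum trivially over the others. This proves the claim.

The lemma is trivial if $q>\cL^{J_2}$. Otherwise every rough $w$ is coprime to $q$, so that the congruence can be detected by an average over characters $\chi$. We replace the indicator function of the arc defining $\cC$ by its Fej\'er mean of order $\lfloor\cL^{2J_2}\rfloor$. The two differ by at most $1$ everywhere, and by $O(\cL^{-J_2})$ at distance more than $\cL^{-J_2}$ from the end points. The resulting error is $O(T\cL^{O(1)-J_2})$. Finally, the principal term is bounded by \eqref{eq:principal}, and the others by \eqref{eq:nonprincipal} with $J=3J_2$.
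\end{proof}

\subsection{Completion of the proof}

By Lemma \ref{lem:reduce}, it remains to show that each term in \eqref{eq:pieces} is $O(x\cL^{-A-10})$. Suppose first that some $T_j\geq X^{2/9}$. Then $g_j\neq\mu'_Y$, unless the term vanishes. Thus $f_j=\varrho\kappa$ for a weight $\kappa$ of size $T_j$, and Proposition \ref{prop:I} applies.

Otherwise every $T_j$ is less than $X^{2/9}$, and so some partial product $T=T_1\cdots T_l$ satisfies
$$
X^{7/18}\leq T\leq X^{11/18}.
$$
Put $\beta=f_1*\dots*f_l$ and $\alpha=f_{l+1}*\dots*f_k$. Apply Lemma \ref{lem:approx} with a parameter $J_2$, to be chosen last, on which the exponents written $O(1)$ below do not depend. Since $E(\alpha*\varrho\kappa)$ is negligible by Proposition \ref{prop:I}, we need only consider $E(\alpha*\gamma)$.

The function $\alpha$ is supported on ideals of norm $\asymp X/T$. By \eqref{eq:principal} and partial summation, the sum over $\xi$ in the definition of $E(\alpha*\gamma)$ makes a total contribution
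$$
\ll\frac XT\cdot\frac1x\cdot T\cL^{O(1)-J_2}=x\cL^{O(1)-J_2}.
$$
The sum over $a$ contributes
$$
\frac14\sum_{z,w}\alpha(\bar z)\gamma(w)F\big(\re(\bar zw)/x\big)\lambda_{[z,w]}.
$$
If $w$ is not primitive, then $\bar zw=a+bi$ is rough and divisible by a rational prime $p\geq y$. Such terms contribute
$$
\ll\cL^{O(1)}\sum_b|\lambda_b|\sum_{p\mid b,\ p\geq y}\frac xp,
$$
which is negligible. There are only $O(T/y)$ imprimitive $w$ in the support of $\gamma$, so the bounds in Lemma \ref{lem:approx} persist when they are removed.

We now divide $\alpha$ and $\gamma$ by $\cL^{O(1)}$ and apply Proposition \ref{prop:II}, with $W^2\asymp T$ and $Z^2\asymp X/T$. First choose $J$ so large that its conclusion gives a contribution $O(x\cL^{-A-10})$. Then choose $J_2$ so large that \eqref{eq:balanced} holds with the corresponding $J_1$, and that the sum over $\xi$ also contributes $O(x\cL^{-A-10})$. This proves \eqref{eq:goal}, and hence Theorem \ref{thm:asymp}.

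\end{document}
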